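\documentclass{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathsf D}
\newcommand{\dd}{\mathsf d}
\newcommand{\U}{\mathcal U}
\newcommand{\RR}{\mathcal R}
\newcommand{\I}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title{Fisher--Laplace Approximations for Hard Crystals and Tethered Membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The harmonic theory of a crystal is a Laplace approximation. It gives no information for hard spheres or for networks of tethers, whose energy is constant wherever it is finite. Such systems have long been predicted to obey Gaussian elasticity, with moduli created by entropy. We prove this for vector-valued lattice fields whose energy is an arbitrary convex function of the local strain, in every dimension $d\ge2$ and at every interior mean strain. The free energy is $C^2$ with positive definite Hessian, and the rescaled displacement converges to the Gaussian field determined by this Hessian. No smoothness, strict convexity, symmetry or monotonicity is assumed. In particular, the face-centred cubic hard-sphere crystal in the Salsburg--Wood close-packing limit has bounded mean square displacement, positive elastic moduli and Gaussian phonons. The Kantor--Kardar--Nelson prediction for phantom membranes follows for all convex tethers. The proof builds on the principle, used by Nava and Sigrist for quantile regression, that Fisher information and expected curvature can replace a degenerate Hessian.
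\end{abstract}

\section{Introduction}

A crystal at positive temperature is described by the displacements $\phi(x)\in\R^m$ of its particles from the sites of a lattice. Their law is proportional to
\begin{equation}\label{model}
e^{-H(\phi)}\,d\phi,\qquad H(\phi)=\sum_xV(\eta_x),\qquad \eta_x=u+\D\phi(x),
\end{equation}
where $\D$ is a difference operator measuring strain and $u$ is the imposed mean strain. The harmonic approximation replaces $V$ by its quadratic Taylor polynomial. It predicts that the Fourier mode with wave vector $k$ is Gaussian with variance of order $|k|^{-2}$.

In two classical models this approximation cannot be formed. The first is the hard-sphere crystal in the limit of close packing, where $\phi$ is uniform on a polytope \cite{SW,SS}. The second is a network of strings in $\R^3$, where the only constraint is an upper bound on the length of each string. Kantor, Kardar and Nelson \cite{KKN} predicted that tethered networks without self-avoidance are Gaussian on large scales. In both models the Hessian of $H$ is zero almost everywhere. The fields are also vector-valued, so the FKG inequality, the maximum principle and the random walk representation used for scalar surfaces are unavailable.

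Nava and Sigrist \cite{NS} meet a vanishing Hessian in Bayesian quantile regression. They observe that the Laplace approximation survives if curvature is read from the variance of the score or from the expected loss. This paper applies that idea to \eqref{model}. The new difficulty is that the information per coordinate stays bounded as the system grows. Only long waves become Gaussian, and all other coordinates act as nuisance parameters.

There are three contributions. First, the averaged curvature, which is the tensor of elastic moduli, exists and is continuous and positive definite for every convex $V$. Second, the Gaussian approximation built from it is asymptotically exact at long wavelengths. Third, these results settle the question of Gaussian elasticity for the two models above.

\subsection{Related Work}

For real-valued fields with uniformly convex pair potentials, the Gaussian limit is due to Naddaf and Spencer \cite{NaSp} and Giacomin, Olla and Spohn \cite{GOS}. Armstrong and Wu \cite{AW} proved that the free energy is $C^2$ under an additional smoothness condition. Sheffield \cite{Sh} proved strict convexity and uniqueness of phases for general convex pair potentials. Variance bounds for degenerate potentials appear in \cite{MP,Da,Se}.

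Two recent papers are closest to this one. Buchholz, Cotar and Schweiger \cite{BCS} obtain the Gaussian limit at zero tilt for a large class of scalar potentials, including non-convex ones. The preprint \cite{OA} obtains it, together with an SLE$_4$ limit, for uniform real Lipschitz functions on the triangular lattice. Both concern real-valued heights with pair interactions.

For vector-valued fields, Koteck\'y and Luckhaus \cite{KL} construct the free energy under growth conditions. Adams, Buchholz, Koteck\'y and M\"uller \cite{ABKM} treat smooth non-convex energies at low temperature and small strain. For hard disks, Ga\'al \cite{Ga} proves orientational order in a model with a prescribed lattice structure, and Richthammer \cite{Ri} proves a logarithmic lower bound on displacements. To our knowledge, neither sharp upper bounds nor a Gaussian limit were known for the two hard models above.

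Several devices are borrowed. The use of a random order in entropy bounds goes back to Kieffer \cite{Ki}. The transport identity with a Jacobian remainder is taken from Cordero-Erausquin \cite{CE}. Moving nearly jammed clusters rigidly follows \cite{Ri,MiPe}. Comparing free and pinned problems in a box is standard in homogenization and is used in \cite{AW}.

Section~\ref{main} states the results, Section~\ref{apps} applies them, and Section~\ref{concl} lists limitations. The proofs are in Appendix~\ref{proofs}.

\section{Convex Lattice Elasticity and Laplace Approximations}\label{main}

Let $d\ge2$, $m,q\ge1$ and $\Lambda_r=[-r,r]^d\cap\Z^d$. Let
\[
\D\phi(x)=\sum_{a\in\Lambda_1}D_a\phi(x+a),\qquad D_a\in\R^{q\times m},\qquad \sum_aD_a=0.
\]
We make three assumptions.
\begin{enumerate}
\item[(A1)] \textbf{(Convexity)} $V:\R^q\to[0,\infty]$ is convex and $0<\int e^{-V}<\infty$. Write $\U$ for the interior of $\{V<\infty\}$.
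\item[(A2)] \textbf{(Homogeneous strains)} Every $s\in\R^q$ equals $\D\ell$ for some linear map $\ell:\R^d\to\R^m$.
\item[(A3)] \textbf{(Rigidity)} The space $\RR$ of solutions of $\D\phi=0$ on $\Z^d$ consists of affine maps.
\end{enumerate}
For $u\in\U$ and $N\ge3$, consider \eqref{model} on $(\Z/N\Z)^d$, with fields taken modulo constants. Put $n=N^d$. Let $Z_N(u)$ be the integral of $e^{-H}$ over fields with $\phi(0)=0$. When values of $\phi$ are needed, we normalize by $\sum_x\phi(x)=0$. For nonzero $k\in(2\pi/N)\Z^d\cap(-\pi,\pi]^d$, put
\[
\hat\phi(k)=\sum_xe^{-ik\cdot x}\phi(x),\qquad G_N(k)=n^{-1}\E\,\hat\phi(k)\hat\phi(k)^*.
\]

\subsection{Fisher Information and Population Curvature}

Suppose for the moment that $V$ is smooth. Let $U(x)$ be a displacement that may depend on the configuration. The indices $\alpha,\beta$ below run over pairs of a site and a component.

\begin{definition}[Score and Fisher information]
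The score and the Fisher information of the perturbation $\phi\mapsto\phi+tU$ are
\[
\delta U=\sum_xV'(\eta_x)\cdot\D U(x)-\sum_\alpha\partial_\alpha U_\alpha,\qquad \I(U)=\E|\delta U|^2.
\]
\end{definition}

Integrating by parts once, and then twice, gives
\begin{equation}\label{info}
\E[F\,\delta U]=\E\sum_\alpha U_\alpha\partial_\alpha F,\qquad
\I(U)=\E\Big[\sum_x\D U(x)^*V''(\eta_x)\D U(x)+\sum_{\alpha,\beta}\partial_\alpha U_\beta\,\overline{\partial_\beta U_\alpha}\Big].
\end{equation}
For deterministic $U$, this is the expected curvature used in \cite{NS}. At a hard wall that quantity is infinite. The useful quantity is the \emph{efficient} information, which is the minimum of $\I(U)$ over all $U$ with a given mean. At long wavelengths it will turn out to be the Hessian of the free energy.

\begin{theorem}[Elastic moduli]\label{thm1}
Under (A1)--(A3), the limit $\sigma(u)=-\lim_Nn^{-1}\log Z_N(u)$ exists for every $u\in\U$. The function $\sigma$ is $C^2$ on $\U$, and $\sigma''(u)$ is positive definite.
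\end{theorem}

\subsection{Validity of the Fisher--Laplace Approximation}

Define the symmetric $m\times m$ acoustic matrix $\mathsf C(\xi)$ by
\[
v\cdot\mathsf C(\xi)v=\D\ell\cdot\sigma''(u)\D\ell,\qquad \ell(x)=(\xi\cdot x)v.
\]
It is positive definite for $\xi\ne0$, by Theorem~\ref{thm1} and Lemma~\ref{korn}(i).

\begin{theorem}[Gaussian elasticity]\label{thm2}
Assume (A1)--(A3) and let $u\in\U$.
\begin{enumerate}
\item[(i)] There is $C$ such that $G_N(k)\le C|k|^{-2}I$ for all $N$ and $k\ne0$.
\item[(ii)] If $0\ne k_N\to0$, then $|k_N|^2G_N(k_N)-\mathsf C(k_N/|k_N|)^{-1}\to0$.
\item[(iii)] For every continuous $f:\R^d/\Z^d\to\R^m$ with Fourier coefficients $\hat f(j)$,
\[
N^{-1-d/2}\sum_xf(x/N)\cdot\phi(x)\ \Longrightarrow\
\mathcal N\Big(0,\sum_{j\in\Z^d\setminus\{0\}}\hat f(j)^*\mathsf C(2\pi j)^{-1}\hat f(j)\Big).
\]
\end{enumerate}
\end{theorem}

\paragraph{Discussion of assumptions.}
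Assumption (A1) allows hard walls, kinks, flat regions and linear growth. Assumptions (A2) and (A3) concern only the lattice. They hold for the full gradient, where $\RR$ consists of translations. They also hold for the symmetrized gradient, where $\RR$ contains infinitesimal rotations as well. Some rigidity is needed, since a periodic floppy mode would make $Z_N$ infinite.

\begin{corollary}[Mean square displacement]\label{cor}
If $d\ge3$, then $\sup_N\E|\phi(0)|^2<\infty$. If $d=2$, then
\[
\frac{\E|\phi(0)|^2}{\log N}\longrightarrow\frac1{4\pi^2}\int_{|\xi|=1}\tr\mathsf C(\xi)^{-1}\,d\xi\in(0,\infty).
\]
\end{corollary}

The proof has three parts. Averaging creates curvature in every direction of strain (Lemma~\ref{local}). The regions where this curvature is available percolate, which bounds the information from below (Proposition~\ref{coercive}). Finally, the efficient information is almost attained by a nearly deterministic perturbation (Proposition~\ref{compare}), and this forces normality.

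\section{Applications}\label{apps}

\subsection{Hard Disks and Spheres at Close Packing}

Let $b_1,\dots,b_d$ be unit vectors with $b_i\cdot b_j=1/2$ for $i\ne j$, and put $b_0=e_0=0$. They generate the triangular lattice if $d=2$ and the face-centred cubic lattice if $d=3$. Place spheres of diameter $1-\eps$ at the points $\sum_ix_ib_i+\eps\phi(x)$. As $\eps\to0$, the conditions that neighbours do not overlap become
\[
\D\phi(x)_{ij}:=(b_j-b_i)\cdot\big(\phi(x+e_j)-\phi(x+e_i)\big)\ge-1,\qquad 0\le i<j\le d.
\]
The uniform law on this polytope is the close-packing model of Salsburg and Wood \cite{SW}. It is \eqref{model} with $u=(1,\dots,1)$, with $V(s)=\sum s_{ij}$ on the positive orthant and $V=\infty$ elsewhere. Indeed, $\sum_x\D\phi(x)=0$, so $H$ is constant on the polytope.

Put $w_i=b_i\cdot\phi$ and let $\nabla_i$ be the forward difference. Then $\D\phi$ is an invertible linear image of the symmetric matrix $(\nabla_iw_j+\nabla_jw_i)$, which gives (A2). If this matrix vanishes, then $\nabla_l\nabla_iw_j$ is symmetric in $l,i$ and antisymmetric in $i,j$, so it is zero. This gives (A3).

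The model therefore has finite and positive definite elastic moduli, including the shear moduli, and its long waves are Gaussian. The mean square displacement is bounded for spheres and is asymptotic to a constant times $\log N$ for disks.

\subsection{Tethered Membranes}

Take $\D=\nabla$ and $q=md$, so that (A2) and (A3) are immediate. For $d=2$ and $m=3$, let $V(s_1,s_2)$ be zero when $|s_1|,|s_2|,|s_1-s_2|\le1$ and infinite otherwise. With $u=0$ this is a triangular network of strings in space. Its mean squared radius of gyration is $\E|\phi(0)|^2\sim c\log N$, and its scaling limit is Gaussian. The same holds for every convex tether potential satisfying (A1), which proves the convex case of the prediction in \cite{KKN}. The choice $V(s)=|s|$ gives the same conclusions for the isotropic total variation prior on multichannel images.

\section{Conclusion and Future Work}\label{concl}

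Convexity of the energy and rigidity of the lattice suffice for Gaussian elasticity. The results have limits. They concern periodic boundary conditions and give no rate of convergence. For hard spheres the limit $\eps\to0$ is taken before $N\to\infty$, so crystallization at a fixed density is not proved. Self-avoidance and tethers with an inner hard core are non-convex and are not covered. A natural next step is to treat the curvature of the hard-sphere constraints as a perturbation of the polytope model.

\begin{thebibliography}{99}\small
\bibitem{ABKM} S. Adams, S. Buchholz, R. Koteck\'y, S. M\"uller. Cauchy--Born rule from microscopic models with non-convex potentials. arXiv:1910.13564.
\bibitem{AW} S. Armstrong, W. Wu. $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. \emph{Comm. Pure Appl. Math.} 75, 2022.
\bibitem{BM} S. Bobkov, M. Madiman. The entropy per coordinate of a random vector is highly constrained under convexity conditions. \emph{IEEE Trans. Inform. Theory} 57, 2011.
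\bibitem{Bo} C. Borell. Convex measures on locally convex spaces. \emph{Ark. Mat.} 12, 1974.
\bibitem{BCS} S. Buchholz, C. Cotar, F. Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian free field. arXiv:2608.14526.
\bibitem{Ca} L. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 2000.
\bibitem{CP} S. Chewi, A.-A. Pooladian. An entropic generalization of Caffarelli's contraction theorem via covariance inequalities. \emph{C. R. Math.} 361, 2023.
\bibitem{CE} D. Cordero-Erausquin. Transport inequalities for log-concave measures, quantitative forms, and applications. \emph{Canad. J. Math.} 69, 2017.
\bibitem{CS} M. Cule, R. Samworth. Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. \emph{Electron. J. Stat.} 4, 2010.
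\bibitem{Da} P. Dario. Upper bounds on the fluctuations for a class of degenerate convex $\nabla\phi$-interface models. arXiv:2302.00547.
\bibitem{Ga} A. Ga\'al. Long-range order in a hard disk model in statistical mechanics. \emph{Electron. Commun. Probab.} 19, 2014.
\bibitem{GOS} G. Giacomin, S. Olla, H. Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. \emph{Ann. Probab.} 29, 2001.
\bibitem{KLS} R. Kannan, L. Lov\'asz, M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete Comput. Geom.} 13, 1995.
\bibitem{KKN} Y. Kantor, M. Kardar, D. Nelson. Statistical mechanics of tethered surfaces. \emph{Phys. Rev. Lett.} 57, 1986.
\bibitem{Ki} J. Kieffer. A generalized Shannon--McMillan theorem for the action of an amenable group on a probability space. \emph{Ann. Probab.} 3, 1975.
\bibitem{KL} R. Koteck\'y, S. Luckhaus. Nonlinear elastic free energies and gradient Young--Gibbs measures. \emph{Comm. Math. Phys.} 326, 2014.
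\bibitem{MP} A. Magazinov, R. Peled. Concentration inequalities for log-concave distributions with applications to random surface fluctuations. \emph{Ann. Probab.} 50, 2022.
\bibitem{MiPe} P. Mi\l o\'s, R. Peled. Delocalization of two-dimensional random surfaces with hard-core constraints. \emph{Comm. Math. Phys.} 340, 2015.
\bibitem{NaSp} A. Naddaf, T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183, 1997.
\bibitem{NS} A. Nava, F. Sigrist. Laplace approximations for mixed-effects and Gaussian process quantile regression. arXiv:2605.21197.
\bibitem{OA} OpenAI. Uniform real Lipschitz surfaces on the triangular lattice. Preprint, github.com/openai/math, 2026.
\bibitem{Ri} T. Richthammer. Lower bound on the mean square displacement of particles in the hard disk model. \emph{Comm. Math. Phys.} 345, 2016.
\bibitem{SW} Z. Salsburg, W. Wood. Equation of state of classical hard spheres at high density. \emph{J. Chem. Phys.} 37, 1962.
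\bibitem{Se} M. Sellke. Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality. arXiv:2402.18737.
\bibitem{Sh} S. Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.
\bibitem{SS} F. Stillinger, Z. Salsburg. Elasticity in rigid-disk and -sphere crystals. \emph{J. Chem. Phys.} 46, 1967.
\bibitem{Ti} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141, 2013.
\end{thebibliography}

\appendix
\section{Proofs}\label{proofs}

\subsection{Notation and Preliminaries}

Fix a linear choice $s\mapsto\ell_s$ in (A2) and put $\varphi=\phi+\ell_u$, so that $\eta=\D\varphi$. The \emph{cell} $x$ is the set $x+\Lambda_1$, and $\eta_x$ is its strain. For a box $Q$, let $\bar Q=Q+\Lambda_2$. The \emph{local configuration} of $Q$ is $\varphi|_{\bar Q}$ modulo $\RR$. Its \emph{boundary configuration} is $\varphi|_{\bar Q\setminus Q}$ modulo $\RR$. Given the field outside $Q$, the law of the former depends only on the latter. We write $\partial_y$ for the gradient in $\phi(y)$. Sites are $*$-adjacent if their $\ell^\infty$ distance is one.

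The following known facts are used.
\begin{enumerate}
\item[(F1)] Linear images of log-concave laws are log-concave. For a log-concave vector $X$, each $\|X\|_p$ is at most $C_p$ times the $3/4$-quantile of $|X|$, and so at most $4C_p\E|X|$ \cite{Bo}.
\item[(F2)] If a log-concave law has covariance of trace at most $\Sigma$, then $\E|g-\E g|^p\le C\Sigma^{p/2}\E|\partial g|^p$ for $p=1,2$ \cite{KLS}.
\item[(F3)] A log-concave density $f$ on $\R^j$ with entropy $h$ satisfies $e^{-h}\le\|f\|_\infty\le e^{j-h}$ \cite{BM}. Also $\PP(f(X)\le e^{-t}\|f\|_\infty)\le2^je^{-t/2}$, because log-concavity gives $\int(f\|f\|_\infty)^{1/2}\le2^j$.
\item[(F4)] Log-concave densities that converge weakly to a density converge in total variation \cite{CS}.
\item[(F5)] Suppose two densities have potentials whose Hessians lie between positive multiples of the identity. Then the Brenier map between them, which is the gradient of a convex function, is bi-Lipschitz \cite{Ca,CP}.
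\item[(F6)] Let $\mathcal C\subset\Z^d$ be finite and $*$-connected. The sites of the infinite component of its complement that are $*$-adjacent to $\mathcal C$ form a connected set \cite{Ti}.
\end{enumerate}

Let $\pi_j$ be the convolution square of the uniform law on $\Lambda_j$.

\begin{lemma}[Korn inequalities]\label{korn}
(i) The Fourier symbol of $\D$ satisfies $|\hat\D(k)v|\ge c|k||v|$.

(ii) For $L\ge1$ there are deterministic kernels $K_y$, $y\in\Lambda_L$, supported in $\Lambda_{CL}$, with the following property. For each $\phi$ there is $r\in\RR$ such that, for all $y\in\Lambda_L$,
\[
\phi(y)-r(y)=\sum_zK_y(z)\D\phi(z),\quad |K_y(z)|\le C(1+|y-z|)^{1-d},\quad \sum_z|\nabla K_y(z)|\le C\log(2L).
\]
\end{lemma}

\begin{proof}
If $\nabla\D\phi=0$, then $\phi$ is affine by (A2) and (A3). A finitely supported functional that vanishes on the common kernel of a family of such functionals lies in their span. Hence every second difference of $\phi$ is a finite linear combination of first differences of $\D\phi$. The Fourier transform gives (i).

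Consider a functional of bounded total mass, supported in $\Lambda_{Cj}$, that annihilates affine maps. It is a combination of second differences with total coefficient $O(j^2)$. We have $\|\nabla\pi_j\|_\infty\le Cj^{-d-1}$ and $\|\nabla^2\pi_j\|_1\le Cj^{-2}$. So the value of this functional on $\pi_j*\phi$ is given by a kernel acting on $\D\phi$. That kernel has range $O(j)$, size $O(j^{1-d})$ and gradient of total mass $O(1)$. For $j=0$ these bounds are read with $j=1$.

Apply this to $(\pi_j-\pi_{2j+1})*(\pi_j+\pi_{2j+1})*\phi$ for $j=0,1,3,\dots$. The sum telescopes to $\phi-\bar\phi$, where $\bar\phi=\pi_J*\pi_J*\phi$ and $J\asymp L$. Apply it also to $\bar\phi(y)-\ell(y)$, where $\ell$ is the affine Taylor polynomial of $\bar\phi$ at $0$. Finally, $\D\ell=\D\bar\phi(0)+\D(\ell-\bar\phi)(0)$ is given by a kernel of size $O(L^{-d})$ with gradient of mass $O(1/L)$. Take $r=\ell-\ell_{\D\ell}$.
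\end{proof}

To justify differentiation we use a negligible regularization. With $\eps_N=N^{-3d}$, put
\[
V_N(s)=-\log\big(e^{-V}*\mathcal N(0,\eps_N^2I)\big)(s)+\eps_N|s|^2 .
\]
Then $\eps_NI\le V_N''\le2\eps_N^{-2}I$, and $V_N\to V$ locally uniformly on $\U$. Moreover $V_N(s)\ge c|s|-C$ and $V_N(s)\ge\dist(s,\U)^2/(2\eps_N^2)$.

\begin{lemma}\label{reg}
Let $u_N\to u\in\U$ and $t=N^{-d-1}$. At mean strain $u_N$, the ratio of the partition functions for $V_N$ and $V$ tends to one. The law of $\phi$ for $V_N$ and the law of $(1-t)\phi$ for $V$ have total variation distance tending to zero.
\end{lemma}

\begin{proof}
Let $H^r=\sum_xV(\eta_x+r_x)$, with partition function $Z(r)$. Since $V$ is bounded near $u$, we have $Z(0)\ge e^{-Cn}$. Linear growth and Lemma~\ref{korn}(i) give $\int e^{-H^r/2}\le N^{Cn}$ for every $r$. Both bounds also hold for $V_N$.

If all $|r_x|,|r'_x|\le ct$, convexity gives $H^r((1-t)\phi)\le H^{r'}(\phi)+Ctn$. Hence $Z(r)/Z(0)\to1$ uniformly for such $r$. Independent $\mathcal N(0,\eps_N^2I)$ offsets violate this bound with probability at most $Cn\exp(-cN^{4d-2})$. So the regularized partition function is at most $(1+o(1))Z(0)$.

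Under the original law, $\sum|\eta_x|\le Cn\log N$ with probability tending to one. On that event the added quadratic term is $o(1)$. The regularized weight of $(1-t)\phi$ is then at least $(1-o(1))e^{-H(\phi)}$. Both claims follow.
\end{proof}

\paragraph{Conventions.}
From now on $\PP$, $\E$, $H$, $G_N$, $\I$ and $\sigma_N=-n^{-1}\log Z_N$ refer to $V_N$. We fix $u_N\to u\in\U$ along an arbitrary infinite set of $N$, and pass to subsequences when needed. Statements hold for large $N$. Constants may depend on the subsequence but not on $N$.

Convexity gives $\E H\le H(0)+\E\langle\partial H,\phi\rangle\le Cn$. By translation invariance, (F1) and Lemma~\ref{korn}(i), all moments of $\eta_x$ and $\nabla\phi(x)$ are bounded. Also $\PP(H>t)\le N^{Cn}e^{-t/2}$, so
\begin{equation}\label{far}
\PP\big(\dist(\eta_x,\U)>1/N\text{ for some }x\big)\le e^{-nN}.
\end{equation}

\subsection{Entropy Bounds}

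Call a cell \emph{tight} if $\dist(\eta_x,\U^c)\le\eps_0$.

\begin{lemma}\label{entropy}
(i) Take $j$ translates of a fixed box $Q$ whose enlargements $\bar Q$ are disjoint. Their local configurations have joint density at most $C_Q^j$.

(ii) For every $\rho>0$ there is $\eps_0>0$ such that any $j$ cells are all tight with probability at most $\rho^j$.
\end{lemma}

\begin{proof}
The entropy of $\phi$ is $\E H+\log Z_N\ge-Cn$. Reveal the sites in a uniformly random order. Let $h_x$ be the conditional entropy of the displacement of $x$ relative to an earlier site, given all differences among earlier sites. Put $h_x=0$ for the first site. Then $\sum h_x$ is the total entropy.

The moment bounds give $h_x\le C+m\log\dist(x,\text{earlier sites})$. This bound has bounded mean over the order. By translation invariance, the negative part of $h_x$ therefore has bounded mean too.

Conditioning reduces entropy. So the joint entropy of all differences within $j$ disjoint boxes is at least the sum of $h_x$ over the sites that are not first in their box. On averaging over the order, it is at least $-Cj$. The moment bounds give an upper bound $Cj$. By subadditivity, both bounds persist when a surjective linear map from a fixed finite list is applied in each box. Now (F3) gives (i).

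For (ii), we may assume that the cells are disjoint. By \eqref{far}, we may also assume that their strains lie in the closed $\eps_0$-neighbourhood $\U^+$ of $\U$. A tight strain leaves $\U^+$ when moved by $\pm3\sqrt q\,\eps_0$ in some coordinate direction. For a given direction, the points of the convex set $\U^+$ with this property meet each parallel line in length at most $C\eps_0$.

Fix one direction for each cell, in one of $q^j$ ways, and condition on the other coordinates of these strains. By the entropy bounds and (F3), the conditional density is at most $(Ce^t)^j$, except with probability $(Ce^{-t/2})^j$. The choice $e^t=\eps_0^{-2/3}$ gives the bound $(C\eps_0^{1/3})^j$.
\end{proof}

By (i) and (F4), we may assume that all local configurations converge in total variation. The limit is a translation-invariant law $\mu$. Under $\mu$ every strain lies in $\U$ almost surely.

\subsection{Curvature of the Expected Energy}

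A \emph{pattern} is a field that is affine outside a finite set, has strain $s_0\in\bar\U$ in cell $0$, and has strain in $\U$ in every other cell. Its \emph{ball} $B$ is a small ball around $s_0$. We choose it so that adding $\ell_{s-s_0}\one_{\Lambda_1}$, for $s\in\bar B$, keeps the other strains in $\U$. This addition changes the strain of cell $0$ to $s$. If $s_0\in\U$, we also require $\bar B\subset\U$.

\begin{lemma}\label{patterns}
There are finitely many patterns such that, for each $g\in\R^q\setminus\{0\}$, one of them satisfies (a) or (b):
\begin{enumerate}
\item[(a)] $\bar B\subset\U$, and the measure $\partial_g^2V$ does not vanish on $B$;
\item[(b)] $\partial_g^2V=0$ on $\U$, $s_0\in\partial\U$, and the line $s_0+\R g$ meets $\U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\ell_s$ with $s\in\U$ is a pattern, and the balls of these patterns cover $\U$. For each ball, the $g$ with $\partial_g^2V=0$ on it form a subspace. So finitely many balls give (a) for all $g$ outside the subspace $\mathcal Z=\{g:\partial_g^2V=0\text{ on }\U\}$.

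Let $g\in\mathcal Z$ be a unit vector. Since $V$ is coercive, $\U$ contains no line parallel to $g$. After possibly changing the sign of $g$, there is $s'\in\partial\U$ with $s'-\gamma g\in\U$ for small $\gamma>0$. In the field $\ell_{s'-\gamma g}+t\ell_g\one_{\Lambda_1}$, increase $t$ from zero until some strain reaches $\partial\U$. This happens for some $t\le\gamma$.

The result is a boundary point of a convex set, namely the set of fields that equal $\ell_{s'-\gamma g}$ off $\Lambda_3$ and have all strains in $\U$. Move to a nearby boundary point with a unique supporting hyperplane. Such points are dense in the boundary. Only cells $x\in\Lambda_2$ can then have strain in $\partial\U$.

Suppose two cells $x\ne x'$ do. Then suitable nonzero normals satisfy $\nu\cdot\D\phi(x)=\nu'\cdot\D\phi(x')$ for all $\phi$. Assumption (A2) gives $\nu=\nu'$. So a nonzero finitely supported functional equals one of its translates, which is impossible.

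Hence a translate of this field is a pattern. Its strain $s_0$ is within $C\gamma$ of $s'$, so (b) holds for small $\gamma$. Condition (b) is open in $g\in\mathcal Z$, and compactness finishes the proof.
\end{proof}

Let $\mathcal O_L$ be the set of boundary configurations of $\Lambda_{8L}$ with the following property. For each $x\in\Lambda_{2L}$ and each of these patterns, some extension agrees on $x+\Lambda_3$, modulo $\RR$, with the pattern translated to $x$, and has all its other strains in $\U$. This set is open.

Call a site \emph{free} if it lies in no tight cell. Let $\mathsf t(y)$ be the least number of free sites of $\Lambda_{8L}$ on a $*$-path from $y$ to $\Lambda_{8L}^c$. Call the box \emph{loose} if $\mathsf t\ge L$ on $\Lambda_{4L}$. If it is not loose, some self-avoiding path of $4L$ sites meets at least $cL$ tight cells. Counting paths and using Lemma~\ref{entropy}(ii), we fix $\eps_0$ so that
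\begin{equation}\label{loose}
\PP(\text{none of $j$ given boxes with disjoint enlargements is loose})\le e^{-Lj}.
\end{equation}

\begin{lemma}\label{flex}
For $s\in\U$ there are $\eps_1>0$ and $L_0$ with the following property. Suppose $L\ge L_0$, the box $\Lambda_{8L}$ is loose, its strains lie in $\U$, and $\varphi$ is within $\eps_1L$ of some $\ell\in\ell_s+\RR$ on $\bar\Lambda_{8L}$. Then its boundary configuration lies in $\mathcal O_L$. Moreover, $\mu(\mathcal O_L)\to1$.
\end{lemma}

\begin{proof}
The function $\zeta=\min(1,\mathsf t/L)$ is constant on tight cells and vanishes off the box. The strain of $(1-\zeta)\varphi+\zeta\ell$ at $x$ is
\[
(1-\zeta_x)\eta_x+\zeta_xs+\sum_aD_a(\zeta_{x+a}-\zeta_x)(\ell-\varphi)(x+a).
\]
The last term is zero at tight cells and $O(\eps_1)$ elsewhere. For small $\eps_1$, all strains therefore remain in $\U$. The new field equals $\ell$ on $\Lambda_{4L}$.

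Two linear maps with strains in $\U$ can be interpolated with a compactly supported cutoff whose gradient is at most $\gamma/(1+|x|)$. This produces convex combinations of their strains, up to $O(\gamma)$. So for large $L$ each pattern can be inserted at each $x\in\Lambda_{2L}$.

Under $\mu$, let $s$ be the conditional mean of $\eta_0$ given the invariant $\sigma$-field. Then $s\in\U$ almost surely. Put $g=\eta-s$. Apply Lemma~\ref{korn}(ii) to $\varphi-\ell_s$, and split $K_y$ into $K_y*\pi_j$ and the remainder. By H\"older's inequality, the uniform distance of $\varphi$ from $\ell_s+\RR$ is at most
\[
CL\Big(L^{-d}\sum_{\Lambda_{CL}}|\pi_j*g|^{2d}\Big)^{1/(2d)}+Cj\log(2L)\max_{\Lambda_{CL}}|g|\qquad(j\le L).
\]
Let $L\to\infty$ and then $j\to\infty$. The ergodic theorem and the moment bounds show that the distance is $o(L)$ in probability. Together with \eqref{loose}, this proves the last claim.
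\end{proof}

Put $\beta(s,g)=V_N(s+g)-V_N(s)-V_N'(s)\cdot g\ge0$. Let $\E_b$ denote expectation in $\Lambda_{8L}$ given the boundary configuration $b$.

\begin{lemma}[Averaged curvature]\label{local}
Let $K\subset\mathcal O_L$ be compact and let $\gamma>0$. For $b\in K$, $x\in\Lambda_{2L}$ and every Sobolev function $g$ of the field in $\Lambda_{8L}$ with values in $\R^q$,
\begin{align}
\E_b|g|&\le\gamma+C_{K,\gamma}\,\E_b\big[|\partial g|+\beta(\eta_x,g)\big],\label{loc1}\\
\E_b|g|^2&\le C_K\,\E_b\big[|\partial g|^2+g\cdot V_N''(\eta_x)g\big].\label{loc2}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: Reduction to one cell.}
Take $p=1$ for \eqref{loc1} and $p=2$ for \eqref{loc2}. If the inequality fails, there are $b_N\to b\in K$ and $g_N$ such that $\E_{b_N}|g_N|^p$ is a positive constant while the expectation on the right tends to zero. For $p=1$, this normalization uses $\beta(s,tg)\le t\beta(s,g)$ for $0\le t\le1$.

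The conditional partition functions are bounded above and below, and the energies grow at least linearly. So the conditional covariances are bounded. By (F2), $g_N$ converges in $L^p$ to a constant $g\ne0$ along a subsequence.

Choose the pattern given by Lemma~\ref{patterns} for $g$. Near the corresponding extension of $b$, use $s=\eta_x\in B$ and complementary linear coordinates. There the density is at least $ce^{-V_N(s)}$. By Fubini's theorem we can fix the other coordinates so that
\[
\int_B\big(|g_N-g|^p+|\nabla g_N|^p+\kappa_N\big)e^{-V_N}\,ds\to0,
\]
where $\kappa_N=\beta(s,g_N)$ if $p=1$ and $\kappa_N=g_N\cdot V_N''g_N$ if $p=2$. Let $\psi$ be smooth, positive on $B$ and zero elsewhere.

\emph{Step 2: The case $p=1$.}
Integrate the term $V_N'\cdot g_N$ by parts and apply Fatou's lemma. This gives
\[
0=\lim\int\psi\kappa_Ne^{-V_N}\ \ge\ \Psi(g):=\int_\U\big[\psi(s)\big(V(s+g)-V(s)\big)-\partial_g\psi(s)\big]e^{-V(s)}\,ds.
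\]
Thus $\Psi$ is an expected loss minus a linear term. In case (a), $\Psi(g)=\int\psi\,[V(s+g)-V(s)-\partial_gV]e^{-V}>0$.

In case (b), integrate along lines in direction $g$, on which $V$ is affine inside $\U$. Each line contributes either $+\infty$ or a positive multiple of the value of $\psi e^{-V}$ at its point of entry into $\U$. That value is zero if there is no such point. The contribution is $+\infty$ if $\psi>0$ at the point of exit. Lines passing near $s_0$ enter or exit inside $B$, so again $\Psi(g)>0$. Both cases give a contradiction.

\emph{Step 3: The case $p=2$.}
In case (a),
\[
\int\psi\,g\cdot V_N''g_N=-\int\partial_gV_N\operatorname{div}(\psi g_N)\to\int\psi\,d(\partial_g^2V)>0.
\]
But the Cauchy--Schwarz inequality shows that the left side tends to zero.

In case (b), apply \eqref{info} to the weight $e^{-V_N}$ on $\R^q$. The score of $\psi g_N$ is bounded in $L^2$. Hence $|\int\psi e^{-V}\partial_gf|\le C\|f\|_{L^2(ds)}$ for all test functions $f$. So $\psi e^{-V}$ is absolutely continuous on almost every line parallel to $g$. This contradicts its jump at $\partial\U$ near $s_0$.
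\end{proof}

\subsection{Concentration and Its Consequences}

\begin{proposition}\label{conc}
For every $\eps>0$ there is $c_\eps>0$ with the following property. Let $F$ be a smooth convex function of the strains with bounded Hessian. Suppose $|\partial F/\partial\eta_x|\le\kappa_x\le1$ for constants $\kappa_x$ with $\sum\kappa_x\le S$. Then
\[
\PP(F\le\E F-\eps S)\le e^{-c_\eps S}.
\]
\end{proposition}

\begin{proof}
Let $\PP_\theta\propto e^{-\theta F}\PP$. Let $\phi\mapsto\phi+w$ be the Brenier map from $\PP$ to $\PP_\theta$ on fields of sum zero. By (F5) it is bi-Lipschitz. The matrix $M=\partial w$ is symmetric with eigenvalues above $-1$. The change of variables formula and $\E\langle\partial H,w\rangle=\E\tr M$ give the relative entropy
\[
\mathrm{Ent}(\PP_\theta|\PP)=\sum_xc_x,\qquad c_x=\E\beta(\eta_x,\D w(x))+\E\tr_x\big(M-\log(I+M)\big)\ge0.
\]
Here $\tr_x$ sums the diagonal entries at site $x$. We have $|\lambda|\le t+C_t(\lambda-\log(1+\lambda))$ and $2|M_{\alpha\beta}|\le|M|_{\alpha\alpha}+|M|_{\beta\beta}$. Hence, for each $t>0$,
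\[
\E|\partial_yw(x)|\le Ct+C_t(c_x+c_y).
\]

Fix $\gamma>0$. By Lemma~\ref{flex}, there are $L$ and a compact $K\subset\mathcal O_L$ of probability at least $1-\gamma^2$. Put $g=\D w(x)$. The vector $\eta_x+g$ is log-concave, so (F1) gives $\|g\|_2\le C(1+\E|g|)$. Use \eqref{loc1} when the boundary configuration around $x$ lies in $K$, and Cauchy--Schwarz otherwise. With $t$ small in terms of $\gamma$, this gives
\[
\E|g|\le2\gamma+C\gamma(1+\E|g|)+C_\gamma\sum_{y\in x+\Lambda_{8L}}c_y.
\]
For small $\gamma$ the term $C\gamma\E|g|$ can be absorbed. Multiply by $\kappa_x$ and sum to get
\[
\E F-\E_\theta F\le\eps S/2+C_\eps\mathrm{Ent}(\PP_\theta|\PP).
\]
With $\theta=1/C_\eps$,
\[
\log\E e^{-\theta(F-\E F)}=\theta(\E F-\E_\theta F)-\mathrm{Ent}(\PP_\theta|\PP)\le\theta\eps S/2.
\]
Markov's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{limit}
The law $\mu$ is ergodic. The sequence $\sigma_N(u_N)$ converges. Both limits depend only on $u$.
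\end{proposition}

\begin{proof}
\emph{Step 1: Ergodicity and flatness.}
Let $f$ be a smooth convex Lipschitz function of finitely many strains, with bounded Hessian. By Proposition~\ref{conc}, the probability that its spatial average falls below the mean by a fixed amount tends to zero. These averages have bounded second moments, so they converge to the mean in $L^1$. This holds on large boxes under $\mu$ and on the whole torus under $\PP$. Every smooth compactly supported local function is a difference of two such $f$. Hence $\mu$ is ergodic.

Apply Lemma~\ref{korn}(ii) with $L=2N$ to the periodic extension of $\phi$. Proposition~\ref{conc} and a union bound show that $\phi$ is within $o(N)$ of an affine map. By periodicity, $\max|\phi-\phi(0)|=o(N)$ in probability.

\emph{Step 2: Pasting.}
Take a second sequence $(R,u'_R)$ with $u'_R\to u$ and local limit $\mu'$. Assume that both free energies converge. They are bounded, by the entropy bounds in the proof of Lemma~\ref{entropy}. Fix $\gamma>0$. On $T=\{0,\dots,R-1\}^d$ put
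\[
\alpha_x=\min\{1-\gamma,\ \dist(x,T^c)/(\gamma R)\}.
\]
By Step 1 and Lemma~\ref{reg}, for large $R$ the unregularized model on the torus of side $R$ gives probability at least $1/2$ to the following event:
\begin{itemize}
\item $\max|\phi-\phi(0)|\le\gamma^3R$;
\item the average of $f$ is at most $\mu'(f)+\gamma$;
\item $\sum_x(1-\alpha_x)|\D\phi(x)|\le C\gamma R^d$.
\end{itemize}

Place $\lfloor N/R\rfloor^d$ copies of $T$ in the torus of side $N$. On each copy use $\alpha\phi$, where $\phi$ ranges over this event with $\phi(0)\in[0,1]^m$. Let the remaining $o(n)$ sites range over a small fixed ball.

A cell inside a copy has strain $\alpha_x\eta'_x+(1-\alpha_x)z$, where $\eta'_x$ is the original strain and $|z-u|\le C\gamma$. For fixed $R$, these strains lie in a compact subset of $\U$. So the cell has energy at most $V(\eta'_x)+C(1-\alpha_x)+o(1)$ as $N\to\infty$. All other cells have strain near $u$. The Jacobian per copy is $\prod\alpha_x^m\ge e^{-C\gamma R^d}$. Removing the global translation costs a factor of at most $(CR)^m$. Therefore
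\[
\liminf_Nn^{-1}\log\Big(Z_N\,\PP\big(\text{average of }f\le\mu'(f)+C\gamma\big)\Big)\ge\lim_RR^{-d}\log Z_R(u'_R)-C\gamma.
\]
Taking $f=0$ and exchanging the two sequences shows that the free energies have the same limit. The displayed probability is then at least $e^{-C\gamma n}$. Since $\gamma$ is arbitrary, Proposition~\ref{conc} forces $\mu(f)\le\mu'(f)$. By symmetry, $\mu=\mu'$.
\end{proof}

Tile $\Z^d$ by \emph{blocks} that are translates of $\Lambda_L$. Let $\mathcal G_L$ be the open set of local configurations of $\Lambda_{8L}$ with boundary in $\mathcal O_L$ and all strains in $\U$. Given a compact $\mathcal K\subset\mathcal G_L$, call a block \emph{good} if the concentric translate of $\Lambda_{8L}$ has local configuration in $\mathcal K$.

\begin{lemma}\label{peierls}
For every $\rho>0$ and all large $L$, the set $\mathcal K$ can be chosen so that any $j$ blocks in $\Lambda_{N/4}$ are all bad with probability at most $\rho^j$.
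\end{lemma}

\begin{proof}
By keeping a fixed fraction of the blocks, we may assume they are $CL$ apart. Take $\eps_1$ from Lemma~\ref{flex} with $s=u$. Call a box \emph{flat} if $\varphi$ is within $\eps_1L$ of $\ell_u+\RR$ on its enlargement.

If a box is not flat, one of $CL^d$ linear functionals from Lemma~\ref{korn}(ii) exceeds $c\eps_1L$. Each is centred and has bounded coefficients of total size $O(L)$. Apply Proposition~\ref{conc} to sums of such functionals. It shows that $i$ given boxes are all non-flat with probability at most $(CL^de^{-cL})^i$. Boxes that are not loose are controlled by \eqref{loose}.

Consider the local configurations that are flat and loose and have all strains within $1/N$ of $\U$. They form a bounded set. As $N\to\infty$ it decreases to a set that lies in $\mathcal G_L$ up to a null set, by Lemma~\ref{flex}. Choose $\mathcal K$ so that the part outside $\mathcal K$ has arbitrarily small volume. Lemma~\ref{entropy}(i) controls this third way of being bad.

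Outside the event in \eqref{far}, one of the three ways applies to at least a third of the blocks. A union bound completes the proof.
\end{proof}

\subsection{A Lower Bound on the Information}

Let $\omega:\R^q\to[0,1]$ be smooth with compact support in $\U$, and equal to one on all strains occurring in $\mathcal K$. Put $\omega_x=\prod_{y\in x+\Lambda_2}\omega(\eta_y)$. For a scalar function $g$ of the configuration,
\begin{equation}\label{trace}
\E\big[|V_N''(\eta_x)|\,\omega_x^2g^2\big]\le C\,\E\Big[g^2+\sum_{y\in x+\Lambda_1}|\partial_yg|^2\Big].
\end{equation}
To see this, apply \eqref{info} to $U=g\omega_x\ell_s(\cdot-x)\one_{x+\Lambda_1}$ and sum over a basis of vectors $s$. The score involves $V_N'$ only on the support of $\omega$, where it is bounded. The same proof works conditionally on the field outside a box containing the cell.

Define
\[
e_x(U)=\D U(x)^*V_N''(\eta_x)\D U(x)+\sum_y|\partial_yU(x)|^2,\qquad \frac1p=\frac12+\frac1{4d},\qquad\frac1{p'}=\frac12-\frac1{4d}.
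\]
Below, a \emph{field} $U$ is a deterministic linear map plus a bounded periodic part with square-integrable derivatives.

\begin{proposition}\label{coercive}
If $\E e_x(U)\le a$ for all $x$, then $\|\D U(x)\|_p\le C\sqrt a$ for all $x$.
\end{proposition}

\begin{proof}
\emph{Step 0: Notation.}
It suffices to treat real $U$ and $x=0$. Let $\mathcal C$ consist of the central block and the bad blocks $*$-connected to it. For $1\le M\le M_*=\lfloor cN/L\rfloor$, let $Q_M=\Lambda_{30ML}$. Let $\E_M$ and $\PP_M$ be conditional on the field outside $Q_M$. Put
\[
A_M=\{\PP_M(|\mathcal C|\le M)\ge1/2\},\qquad A_0=\emptyset.
\]
There are at most $C_d^M$ possible clusters of size at most $M$. Lemma~\ref{peierls} gives $\PP(A_M^c)\le C(C_d\rho)^M$.

Let $\Sigma$ be one plus the trace of the conditional covariance of the field in $Q_M$. Each of its moments is polynomial in $M$. We write $\mathsf P$ for quantities of the form $C(2^M\Sigma)^{C'}$, where $C'$ depends only on $d$. Put $\mathsf e=\E_M\sum_{x\in Q_M}e_x(U)$ and $\bar U=\E_MU$. By (F2),
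\begin{equation}\label{fluct}
\E_M\sum_{x\in Q_M}|U(x)-\bar U(x)|^2\le C\Sigma\mathsf e.
\end{equation}

\emph{Step 1: Control on a surrounding layer.}
Fix an outside configuration in $A_M$. Some cluster $\mathcal C_0$ of size at most $M$ has $\PP_M(\mathcal C=\mathcal C_0)\ge C_d^{-M}/2$. Let $T$ be the union of the blocks in its exterior boundary, which is connected by (F6). Let $D$ be the union of $\mathcal C_0$ and the finite components of its complement.

On $\{\mathcal C=\mathcal C_0\}$ all blocks of $T$ are good. So \eqref{loc2} and \eqref{fluct} give $|\D\bar U|^2\le\mathsf P\mathsf e$ within distance $L$ of $T$. Apply Lemma~\ref{korn}(ii) at a fixed scale around each site of $T$, and compare the resulting elements of $\RR$ along paths in $T$. This gives $r\in\RR$ such that $Z=U-r$ satisfies
\begin{equation}\label{layer}
\E_M|Z(y)|^2\le\mathsf P\mathsf e\qquad\text{whenever }\dist_\infty(y,T)\le10.
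\end{equation}

\emph{Step 2: Control inside.}
Let $\Gamma$ be the product of $\omega_x$ over the cells that meet both $D$ and $D^c$. It equals one on $\{\mathcal C=\mathcal C_0\}$, and it depends only on sites covered by \eqref{layer}. Put $W=\Gamma\one_DZ$ and $z=|\one_D\E_MZ|$.

We bound the conditional information $\I_M(W)$ using \eqref{info}. Cells inside $D$ contribute at most $\mathsf e$. Cells meeting both $D$ and $D^c$ contribute at most $\mathsf P\mathsf e$, by \eqref{trace} and \eqref{layer}. With indices in $D$, the derivative term equals
\[
\Gamma^2\sum\partial_\alpha Z_\beta\,\partial_\beta Z_\alpha+2\Gamma\sum Z_\beta\,\partial_\alpha\Gamma\,\partial_\beta Z_\alpha+\Big(\sum Z_\alpha\partial_\alpha\Gamma\Big)^2.
\]
The last square involves only sites in \eqref{layer}. Thus the uncontrolled values of $Z$ enter only linearly, and $\I_M(W)\le\mathsf P(\mathsf e+z\sqrt{\mathsf e})$.

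The first identity in \eqref{info}, with $F$ linear, gives the Cram\'er--Rao bound $|\E_MW|^2\le\Sigma\,\I_M(W)$. By \eqref{fluct}, $|\E_MW|\ge z\,\E_M\Gamma-C\sqrt{\Sigma\mathsf e}$. Together these give $z^2\le\mathsf P\mathsf e$. Hence $\E_M|\D U(0)|^2\le\mathsf P\mathsf e$ on $A_M$.

\emph{Step 3: Summation.}
H\"older's inequality gives
\[
\|\one_{A_M\setminus A_{M-1}}\D U(0)\|_p\le(|Q_M|a)^{1/2}\,\|\one_{A_{M-1}^c}\mathsf P^{1/2}\|_{4d}.
\]
If $\rho$ is small in terms of $d$, the sum over $M$ is at most $C\sqrt a$. The remaining event $A_{M_*}^c$ has probability at most $e^{-cN}$. Since $\|\D U(0)\|_2^2\le N^{3d}a$, it also contributes at most $C\sqrt a$.
\end{proof}

We fix such $\rho$, $L$ and $\mathcal K$ from now on.

\subsection{Perturbations That Respect the Walls}

Join any two sites of cell $x$ by a link of length $\omega_x$. Let $\dd$ be the resulting path distance on the torus. A link shorter than one has its cell centred in a bad block. By Lemma~\ref{peierls}, the $\dd$-ball of radius $6$ around $x$ leaves $x+\Lambda_t$ with probability at most $Ce^{-ct}$, for $t\le N/8$. Also $|\partial_y\dd|\le C$. Hence
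\[
S_x=\sum_y(5-\dd(x,y))_+
\]
and its derivatives $\partial_yS_x$ have bounded moments of all orders. For deterministic $h$, define
\[
h^\sharp(x)=\frac{\sum_y(1-\dd(x,y))_+h(y)}{\sum_y(1-\dd(x,y))_+},\qquad\text{with sums over }y\in x+\Lambda_{N/4}.
\]
The denominator is at least one. The $\dd$-ball of radius $4$ has at most $S_x$ sites and diameter at most $CS_x$. So if $h$ is $1$-Lipschitz and $a\in\Lambda_1$,
\begin{equation}\label{sharp}
\begin{gathered}
|h^\sharp(x)-h(x)|\le CS_x,\qquad |h^\sharp(x+a)-h^\sharp(x)|\le CS_x^2\omega_x,\\
|\partial_yh^\sharp(x)|\le CS_x^2\one\{|y-x|\le CS_x\}.
\end{gathered}
\end{equation}
The middle bound can fail if that ball leaves $x+\Lambda_{N/8}$. This event has probability $e^{-cN}$, and the quantities concerned are polynomial in $N$. Its contribution is $o(1)$ and is omitted below. By \eqref{trace} and \eqref{sharp},
\begin{equation}\label{upper}
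\E e_x(h^\sharp)\le C.
\end{equation}

\subsection{The Efficient Information}

Every centred Lipschitz function equals $\delta(\partial F)$ for some $F$ with $\partial F$ bounded and $\partial^2F\in L^2$. One obtains $F$ by integrating the Langevin semigroup in time, using the strong convexity of $H$. Since $\partial^2F$ is symmetric, $\I(\partial F)=\sum_x\E e_x(\partial F)$. We use this in two cases.

\emph{Homogeneous strain.} Let $k=0$ and let $h=\ell$ be a complex linear map. Put
\[
a_N=(\D\ell)^*\sigma_N''(u_N)\D\ell.
\]
For $U=\ell+\chi$ with $\chi$ periodic, define $\I(U)$ by the right side of \eqref{info}. Differentiating $\log Z_N$ gives $na_N=\I(\ell)-\Var(\delta\ell)$. So \eqref{info} gives $\I(\ell+\chi)=na_N+\Var(\delta\ell+\delta\chi)$. Let $U^\circ=\ell+\partial F$, where $\delta(\partial F)=\E\delta\ell-\delta\ell$.

\emph{Plane wave.} Let $k\ne0$, $v\in\mathbb C^m$ and $h(x)=e^{ik\cdot x}v/(i|k|)$. Put
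\[
a_N=|k|^{-2}v^*G_N(k)^{-1}v,\qquad w=G_N(k)^{-1}v/(i|k|).
\]
Let $U^\circ=\partial F$, where $\delta U^\circ=\hat\phi(k)^*w$. For periodic $U$, \eqref{info} gives
\begin{equation}\label{dual}
\E[\hat\phi(k)\,\delta U]=\sum_xe^{-ik\cdot x}\E U(x).
\end{equation}

In both cases $(U^\circ-h)(x)$ is $e^{ik\cdot x}$ times the translate of $(U^\circ-h)(0)$. Moreover,
\begin{equation}\label{opt}
\E\D U^\circ=\D h,\qquad \E e_x(U^\circ)=a_N.
\end{equation}

Take $v$ to be an eigenvector for the least eigenvalue of $G_N(k)$, and take $U=h^\sharp$ in \eqref{dual}. Cauchy--Schwarz and \eqref{upper} give $G_N(k)^{-1}\le C|k|^2I$ for small $k$. Thus $|w|\le C|k||v|$ for small $k$. Now let $U-h$ be periodic with $\sup_x|\E U-h|\le C'$, and let $v$ be bounded. In both cases, expanding the square gives
\begin{equation}\label{pyth}
\I(U)=na_N+\E|\delta(U-U^\circ)|^2+O(C'|k|n).
\end{equation}
In particular $a_N$ is bounded, by \eqref{upper}.

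A \emph{problem with limit $(u,\ell)$} is a sequence $(u_N,h_N)$ with $u_N\to u$, of one of two kinds. Either $h_N=\ell$, or $h_N$ is a plane wave with $k_N\to0$, $k_N/|k_N|\to\xi$, $v_N\to v$ and $\ell(x)=(\xi\cdot x)v$.

\begin{proposition}\label{compare}
Take two problems on the same tori with the same limit, and mark the second with primes. Suppose $a_N\to a$. For every $\eps>0$, along a subsequence there are fields $U'$ with $U'-h'$ periodic,
\[
\I'(U')\le(a+\eps)n\qquad\text{and}\qquad\sup_x\E'|U'(x)-h'(x)|^2\le C_\eps.
\]
\end{proposition}

\begin{proof}
\emph{Step 0: Notation.}
Choose one function $\omega$ that works for both problems. Let $Q=\Lambda_R$, and let $\mathcal F$ be generated by its local configuration. Put
\[
\mathcal E(U)=\sum_{x+\Lambda_1\subset Q}\D U(x)^*V_N''(\eta_x)\D U(x)+\sum_{x,y\in Q}|\partial_yU(x)|^2.
\]
Write $|\cdot|_s$ for normalized spatial $\ell^s$ norms. We let $N\to\infty$ first and then $R\to\infty$, and $o(\cdot)$ refers to this order.

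\emph{Step 1: Localizing the optimizer.}
Let $\Pi$ be the orthogonal projection of $\ell^2(Q)$ onto $\RR$. Put
\[
\tilde U=\ell+(I-\Pi)\big(\E[U^\circ|\mathcal F]-\ell\big).
\]
By the Markov property, $\partial_y$ commutes with $\E[\cdot|\mathcal F]$ for $y\in Q$. The map $I-\Pi$ preserves strains and does not increase the derivative term. So Jensen's inequality and \eqref{opt} give
\begin{equation}\label{jensen}
\E\mathcal E(\tilde U)\le|Q|a_N.
\end{equation}

\emph{Step 2: The localized field is close to $\ell$.}
Put $g_N=\D(U^\circ-h)(0)$. It is centred, it is bounded in $L^p$ by Proposition~\ref{coercive}, and $\E|\partial g_N|^2\le C$.

The marginals of the measure $g_N\PP$ on any local configuration are precompact in total variation. To see this, multiply by a smooth function of the nearby strains that is supported where they lie in a compact subset of $\U$. By the $L^p$ bound, this can be done with arbitrarily small change in total variation. The new density has derivatives bounded in $L^1$ in every coordinate of the box. Its marginal inherits these bounds and is tight, so the Kolmogorov--Riesz criterion applies.

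Along a subsequence, all these marginals therefore converge to those of $g\mu$, for a centred $g\in L^p(\mu)$. Put $\Delta=\E[U^\circ-h|\mathcal F]$, which is defined at all sites. The phases $e^{ik\cdot x}$ tend to one locally. By ergodicity of $\mu$, there are $\eps_j\to0$, independent of $R$ and $z$, such that
\[
\limsup_N\E|\pi_j*\D\Delta(z)|\le\eps_j.
\]
Split $K_y$ as in the proof of Lemma~\ref{flex}. This gives
\[
\limsup_N\E\Big|\sum_zK_y(z)\D\Delta(z)\Big|\le CR\eps_j+Cj\log(2R).
\]
The projection $\Pi$ is bounded on every $\ell^s(Q)$, uniformly in $R$, and $h-h(0)\to\ell$ on $Q$. Hence $\E|\tilde U-\ell|_1=o(R)$.

Since $1/p-1/p'<1/d$, Young's inequality and Lemma~\ref{korn}(ii) give the first bound below. Interpolation then gives the second:
\begin{equation}\label{sub}
\E|\tilde U-\ell|_{p'}^p\le CR^p,\qquad |\tilde U-\ell|_2=o(R)\ \text{in probability}.
\end{equation}

\emph{Step 3: Cutoffs.}
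Fix small $\gamma,\tau>0$. Put $Q'=\Lambda_{R-\sqrt R}$, $Y=\ell^\sharp$, and $Z=\tilde U-Y$ on $Q'$. We use four cutoffs with values in $[0,1]$.
\begin{itemize}
\item The density of $\PP'$ with respect to $\PP$ on $\mathcal F$ is a continuous function of the boundary configuration. It tends to one in probability, by Proposition~\ref{limit}. Choose a Lipschitz function $\vartheta$ of the boundary configuration that vanishes where this density exceeds $1+\gamma$, with $\E'\vartheta\to1$.
\item Let $\Gamma=\min_{x\in Q'}\min\{1,(\dd(x,(x+\Lambda_{\log^2R})^c)-5)_+\}$. The probability $\PP'(\Gamma<1)$ decays faster than any power of $R$. On $\{\Gamma>0\}$, the variables $S_x$ and $\partial_yS_x$, for $x\in Q'$, are bounded by a power of $\log R$.
\item Let $\theta=\Theta(|Z|_2/R)$. Here $\Theta$ is Lipschitz, equals one near zero, vanishes on $[\tau,\infty)$, and satisfies $|t\Theta'(t)|\le\tau$.
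\item Let $f$ be deterministic, equal to one on $\Lambda_{(1-2\gamma)R}$ and zero off $\Lambda_{(1-\gamma)R}$, with Lipschitz constant $C/(\gamma R)$.
\end{itemize}
Put $\lambda_x=\vartheta\Gamma\theta f^\sharp(x)$ and $\chi(x)=\lambda_xZ(x)$. Because of $\Gamma$, the field $\chi$ is $\mathcal F$-measurable and supported in $\Lambda_{(1-\gamma/2)R}$. Because of $\theta$, it is bounded by a constant depending on $R$.

\emph{Step 4: Energy in one box.}
For $y\in Q$,
\begin{align*}
\D(Y+\chi)(x)&=(1-\lambda_x)\D Y(x)+\lambda_x\D\tilde U(x)+\sum_aD_a(\lambda_{x+a}-\lambda_x)Z(x+a),\\
\partial_y(Y+\chi)(x)&=(1-\lambda_x)\partial_yY(x)+\lambda_x\partial_y\tilde U(x)+Z(x)\partial_y\lambda_x.
\end{align*}
Call the last term in each line the error. By convexity, the other terms have energy at most $\vartheta\mathcal E(\tilde U)+\sum_{x\in Q}(1-\lambda_x)e_x(Y)$.

For $x\in\Lambda_{(1-3\gamma)R}$ we have $\lambda_x=\vartheta\Gamma\theta$. By \eqref{sub}, $\E'(1-\lambda_x)=o(1)$. By \eqref{jensen} and \eqref{upper},
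\[
J:=\E'\Big[\vartheta\sum_{x\in Q',\,y\in Q}|\partial_yZ(x)|^2\Big]\le C|Q|.
\]
Hence $\E'\sum_{y\in Q}|\partial_y\lambda_x|^2\le C_\tau R^{-2}$ for these $x$. Now \eqref{sharp}, Cauchy--Schwarz and \eqref{trace} with $g=1-\lambda_x$ give $\E'[(1-\lambda_x)e_x(Y)]=o(1)$. The other sites contribute at most $C\gamma|Q|$. So the main terms have expected energy at most $(a+C\gamma+o(1))|Q|$.

For the error, \eqref{sharp} gives
\[
|\lambda_{x+a}-\lambda_x|\le C\vartheta\Gamma\theta S_x^2\omega_x/(\gamma R).
\]
Apply \eqref{trace} with $g=\vartheta\Gamma\theta S_x^2|Z(x+a)|/(\gamma R)$. The choice of $\Theta$ gives
\[
\sum_{x\in Q'}|Z(x)|^2\sum_{y\in Q}|\partial_y\theta|^2\le\tau^2\sum_{x\in Q',\,y\in Q}|\partial_yZ(x)|^2.
\]
Terms containing $\partial\Gamma$ are polynomial in $R$ and vanish on $\{\Gamma=1\}$, so their expectation is $o(1)$. Terms from \eqref{trace} containing $\partial Z$ or $\partial\theta$ carry a factor $(\log R)^C/(\gamma R)^2$. The expected energy of the error is therefore at most
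\[
\frac{C}{(\gamma R)^2}\,\E'\Big[\vartheta\theta\sum_{x\in Q'}\tilde S_x|Z(x)|^2\Big]+(C\tau^2+o(1))J+o(1),
\]
where the weights $\tilde S_x$ have bounded moments of all orders. On $\{\theta>0\}$, H\"older's inequality gives
\[
|Q'|^{-1}\sum_x\tilde S_x|Z(x)|^2\le|\tilde S|_{4d}\,|Z|_2\,|Z|_{p'}\le\tau R\,|\tilde S|_{4d}\,|Z|_{p'}.
\]
By \eqref{sub}, the error thus has expected energy at most $(C\tau/\gamma^2+o(1))|Q|$. Choose $\gamma$ small, then $\tau$ small, then $R$ large. This gives
\begin{equation}\label{box}
\limsup_N\E'\mathcal E(Y+\chi)\le(a+\eps/2)|Q|.
\end{equation}

\emph{Step 5: Assembling the boxes.}
Place translates $z+Q$ with disjoint enlargements in the torus, covering all but $O(n/R)+o(n)$ sites. Let $\chi^z$ be the translate of $\chi$, and put
\[
U'=(h')^\sharp+\sum_ze^{ik'\cdot z}\chi^z.
\]
The bound on $U'-h'$ follows from \eqref{sharp} and the boundedness of $\chi$.

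The gradient of $h'(z+\cdot)-e^{ik'\cdot z}\ell$ is bounded and tends to zero locally. So by \eqref{trace}, \eqref{sharp} and \eqref{box}, the terms of \eqref{info} belonging to one box total at most $(a+\eps/2+o(1))|Q|$.

We have no bound on the derivatives of $\chi$ in boundary variables, but they drop out of \eqref{info}. Suppose $y$ lies in $z+Q$, $x$ does not, and $\partial_x\chi^z(y)\ne0$. Almost surely this implies that $\Gamma>0$ in that box and that $y$ is at distance at least $\gamma R/2$ from its complement. Then $\partial_y(h')^\sharp(x)=0$. No other $\chi^{z'}$ depends on $\phi(y)$. Hence $\partial_yU'(x)=0$, and the corresponding product in \eqref{info} vanishes.

All terms not belonging to one box are therefore those of $(h')^\sharp$. By \eqref{sharp} and \eqref{upper}, they total $O(n/R)+o(n)$. Taking $R$ large completes the proof.
\end{proof}

Combining Proposition~\ref{compare} with \eqref{pyth} gives $\limsup a'_N\le a+\eps$ along a subsequence. The two problems play symmetric roles, and the starting subsequence was arbitrary. Hence
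\begin{equation}\label{same}
a_N-a'_N\to0\qquad\text{for any two problems with the same limit.}
\end{equation}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By Proposition~\ref{limit}, $\sigma_N$ converges locally uniformly on $\U$. By Lemma~\ref{reg}, the limit is the free energy $\sigma$ of the original model.

Whenever $u_N\to u$, the matrices $\sigma_N''(u_N)$ are bounded, and \eqref{same} gives $\sigma_N''(u_N)-\sigma_N''(u)\to0$. So the Hessians are bounded and equicontinuous on compact sets. By the Arzel\`a--Ascoli theorem, $\sigma$ is $C^2$ and $\sigma_N''\to\sigma''$ locally uniformly.

Proposition~\ref{coercive} and \eqref{opt} give $|\D\ell|^2\le Ca_N$. By (A2), $\sigma''(u)$ is positive definite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
\emph{Step 1: Covariances.}
Consider any plane wave. Proposition~\ref{coercive}, \eqref{opt} and Lemma~\ref{korn}(i) give $|v|^2\le Ca_N$, uniformly in $k$. Every subsequence has a further subsequence on which this holds, so (i) follows for the regularized model. For (ii), pass to a subsequence on which $k_N/|k_N|$ converges. Then apply \eqref{same} to the plane wave and the homogeneous strain with the same limit.

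By Lemma~\ref{reg}, the vectors $|k|n^{-1/2}\hat\phi(k)$ are also tight in the original model, uniformly in $k$. By (F1), they have bounded fourth moments in both models. Their covariances in the two models therefore differ by $o(1)$. This proves (i) and (ii).

\emph{Step 2: Normality.}
Let $X$ be the statistic in (iii). By (i), $\Var X\le C\sup|f|^2$, so we may assume that $f$ is a trigonometric polynomial. By (ii), $\Var X$ converges to the stated variance $s^2$. By Lemma~\ref{reg}, it suffices to treat the regularized model.

Now $X$ is a finite sum of terms $n^{-1/2}\delta U^\circ$. Each belongs to a plane wave problem with $k=2\pi j/N$, and the vectors $v_N$ converge by (ii). Apply Proposition~\ref{compare} to two copies of each problem. Let $W$ be the sum of the resulting fields $n^{-1/2}U'$. By \eqref{pyth}, along a subsequence,
\[
\E|X-\delta W|^2\le C\eps+o(1).
\]
By \eqref{dual}, the derivative of $X$ along the sum of the deterministic fields $n^{-1/2}h$ is $\Var X$. The coefficients of $X$ are $O(N^{-1}n^{-1/2})$, and $U'-h$ is bounded in $L^2$. Therefore
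\[
\E\Big|\sum_\alpha W_\alpha\partial_\alpha X-\Var X\Big|\le C_\eps/N.
\]
The first identity in \eqref{info} now gives
\[
\limsup_N\big|\E[Xe^{itX}]-its^2\E e^{itX}\big|\le C\sqrt\eps
\]
along that subsequence. Since $\eps$ is arbitrary, the characteristic function $\psi$ of any limit law of $X$ satisfies $\psi'(t)=-ts^2\psi(t)$. So the limit is $\mathcal N(0,s^2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We have $\E|\phi(0)|^2=n^{-1}\sum_{k\ne0}\tr G_N(k)$. For $d\ge3$ this is bounded, by Theorem~\ref{thm2}(i).

For $d=2$, the modes with $|k|>\gamma$ contribute $O_\gamma(1)$. On the other modes, Theorem~\ref{thm2}(ii) allows us to replace $G_N(k)$ by $\mathsf C(k)^{-1}$. The relative error vanishes as $N\to\infty$ and then $\gamma\to0$. Comparing the sum with an integral in polar coordinates gives the stated limit.
\end{proof}

\end{document}
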